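\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Faster shortest cycle approximation using odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider approximating the girth of an undirected graph with $n$ vertices, $m$ edges and non-negative real edge lengths. The best known trade-off, completed by Kadria, Roditty and Vassilevska Williams [ESA'26], gives stretch $2k/3$ in $\Ot(m+n^{1+2/k})$ time for every integer $k\ge2$. No better exponent was known for any stretch below $(2k+2)/3$, even in unweighted graphs.

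For every $k\ge3$ we obtain stretch $(2k+1)/3+\eps$ in $\Ot(m+n^{1+2/(k+\gamma)})$ time, where $\gamma=0.28$ (and $\gamma=0.157$ for $k=3,5,8$). For unweighted graphs we obtain stretch $5/3$ in $O(n^{1.891})$ time. This refutes the conjecture of Roditty and Vassilevska Williams [SODA'12] that stretch below $2$ requires essentially quadratic time. Stretch $5/3+\eps$ takes truly subquadratic time in weighted graphs too, provided that $m$ is truly subquadratic. Our algorithms use fast matrix multiplication.
\end{abstract}

\section{Introduction}
The \emph{girth} $g$ of an undirected graph is the minimum length of a cycle in it. An algorithm has \emph{stretch} $c$ if it returns a cycle of length at most $cg$. In unweighted graphs, Itai and Rodeh~\cite{IR78} obtained stretch $4/3$ in $O(n^2)$ time, and Roditty and Vassilevska Williams~\cite{RV12} obtained stretch $2$ in $\Ot(n^{5/3})$ time. General trade-offs followed in~\cite{DKS17,KRS22,RT25}.

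For weighted graphs, the first subquadratic algorithm is due to Ducoffe~\cite{Duc21}. Kadria, Roditty, Sidford, Vassilevska Williams and Zwick~\cite{KRS23} proved the following statement for even $k$, and Kadria, Roditty and Vassilevska Williams~\cite{KRV26} proved it for odd $k$.
\begin{center}
Stretch $2k/3$ is achievable in $\Ot(m+n^{1+2/k})$ time, for every integer $k\ge2$.
\end{center}
Since then, Kadria~\cite{Kad26} has made these algorithms deterministic, and Yablon~\cite{Yab26} has saved logarithmic factors when the stretch is nearly logarithmic. For constant stretch the statement remains the state of the art, with or without weights.

The numerator $2k$ is even for a reason. In an unweighted graph with a triangle, the algorithm must return a cycle of length at most $2k$. Its running time reflects the fact that a graph without such cycles has $O(n^{1+1/k})$ edges. Forbidding cycles of length $2k+1$ as well changes the extremal number of edges by a factor of at most two, because one can pass to a bipartite subgraph. Accordingly, allowing stretch $(2k+1)/3$ has so far bought nothing. The same exponent $1+2/k$ appears in the algorithm of Abboud, Safier and Wallheimer~\cite{ASW25} for triangle detection in $C_{2k+1}$-free graphs. For $k=2$, Roditty and Vassilevska Williams~\cite{RV12} conjectured that no truly subquadratic algorithm has stretch $2-\eps$ (see also~\cite{DKS17,Duc21}).

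\begin{problem}\label{P}
Is stretch $(2k+1)/3$ polynomially cheaper than stretch $2k/3$? Ideally, can it be obtained in $\Ot(m+n^{1+2/(k+1/2)})$ time?
\end{problem}

Our bounds depend on the exponent $\omega(\kappa)$ of multiplying an $n\times n^\kappa$ matrix by an $n^\kappa\times n$ matrix. Let
\[
\gamma^*=\sup_{0<\kappa\le1}\frac{\kappa-2(\omega(\kappa)-2)}{2(\omega(\kappa)-1)},
\qquad
\gamma_k=\begin{cases}\gamma^*&\text{if }k\notin\{3,5,8\},\\ 2\gamma^*/(3+2\gamma^*)&\text{if }k\in\{3,5,8\}.\end{cases}
\]
Current bounds give $\gamma_k>0.28$ in the first case and $\gamma_k>0.157$ in the second.

\begin{theorem}\label{T-main}
Fix an integer $k\ge3$ and reals $\eps>0$ and $0<\gamma<\gamma_k$. Given an undirected graph with non-negative real edge lengths, one can find, with high probability, a cycle of length at most $(\frac{2k+1}{3}+\eps)g$ in $\Ot(m+n^{1+2/(k+\gamma)})$ time.
\end{theorem}

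This improves the exponent of~\cite{KRV26} for every stretch strictly between $(2k+1)/3$ and $(2k+2)/3$.

\paragraph{Stretch below 2.}
The case $k=2$ of the method refutes the conjecture of~\cite{RV12}.

\begin{theorem}\label{T-unw}
Given an unweighted undirected graph, one can find, with high probability, a cycle of length at most $\frac53g$ in $O(n^{1.891})$ time.
\end{theorem}

\begin{theorem}\label{T-w2}
Fix $\eps>0$ and $0<\beta\le1/2$. Given an undirected graph with non-negative real edge lengths and $m\le n^{2-\beta}$, one can find, with high probability, a cycle of length at most $(\frac53+\eps)g$ in $O(n^{2-\beta/14})$ time.
\end{theorem}

\begin{center}
\begin{tabular}{l|ccccc}
Stretch & $5/3$ (unweighted) & $7/3+\eps$ & $3+\eps$ & $11/3+\eps$ & $13/3+\eps$\\\hline
Previous exponent of $n$ & $2$ & $1.667$ & $1.5$ & $1.4$ & $1.334$\\
New exponent of $n$ & $1.891$ & $1.634$ & $1.468$ & $1.388$ & $1.319$
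\end{tabular}
\end{center}

These numbers use a matrix multiplication bound from recent preprints~\cite{Ope26,Uzn26}, but the polynomial improvements do not depend on it. The older bound of~\cite{VXXZ24} gives $0.198$, $0.116$ and $1.918$ in place of $0.28$, $0.157$ and $1.891$, and it suffices for Theorem~\ref{T-w2}.

\paragraph{What remains open.}
If $\omega(1)=2$ then $\gamma^*=1/2$, and for $k\notin\{3,5,8\}$ Theorem~\ref{T-main} comes arbitrarily close to the ideal bound of Problem~\ref{P}. We do not reach that bound unconditionally. We also do not improve the running time at stretch exactly $2k/3$, and our results say nothing about combinatorial algorithms.

\paragraph{Tools.}
We use the clusters of Thorup and Zwick~\cite{TZ05}, explored until a cycle appears as in~\cite{KRS23,KRV26}, and degree partitioning in the style of~\cite{AYZ97,Mar13}. We use low-diameter decompositions~\cite{Bar96,MPX13}, which were applied to distributed girth approximation in~\cite{CCD26}. Finding large inner products by aggregating vectors and then multiplying matrices is Valiant's approach to the light bulb problem~\cite{Val15} (see also~\cite{KKK18}). We combine it with sketching as in~\cite{CCF04,Pag13}. That the absence of short odd cycles has spectral consequences is classical; see Alon and Kahale~\cite{AK98}. The main new ingredient is Lemma~\ref{L-sep}, which turns this absence into a low-dimensional test for pairs of vertices that close a cycle.

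\section{Preliminaries}
Let $G=(V,E,\ell)$ be given by adjacency lists, and assume that it contains a cycle. We write $\delta(u,v)$ for the distance between $u$ and $v$, and $\delta(u,A)$ for the distance from $u$ to a set $A$, with $\delta(u,\emptyset)=\infty$. The largest edge length on a cycle $C$ is $M(C)$. A walk is \emph{non-backtracking} if it never uses the same edge twice in succession. In a tree, a non-backtracking walk is the unique path between its endpoints. A path in a rooted tree is \emph{vertical} if one endpoint is an ancestor of the other.

The parameters $k,\eps,\gamma,\beta$ are constants, and $n$ is sufficiently large. ``Whp'' means with probability $1-n^{-c}$ for any desired constant $c$. The notation $\Ot$ hides polylogarithmic factors. We write $f\lesssim f'$ if $f\le2^{O(\sqrt{\log n})}f'$, and $f\approx f'$ if $f\lesssim f'\lesssim f$. Norms are Euclidean.

\begin{lemma}\label{L-mm}
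(a) {\rm\cite{VXXZ24}} $\omega(1/2)<2.043$.\quad
(b) {\rm\cite{Uzn26}} $\omega(\kappa)\le1+\kappa+\frac1{4\kappa}$ for $\frac12\le\kappa\le1$.
\end{lemma}
Part (b) builds on~\cite{Ope26}; see also~\cite{ABZ26}. Part (a) gives $\gamma^*>0.198$, and part (b) with $\kappa=0.64$ gives $\gamma^*>0.28$. Always $\gamma^*\le1/2$. The exponents depend only on the characteristic of the field, so they apply to matrices of $O(\log n)$-bit integers.

\begin{lemma}[Johnson--Lindenstrauss, in the form of~\cite{Ach03}]\label{L-jl}
Let $X$ be a set of $n^{O(1)}$ vectors and let $0<\eta\le1/2$. Let $\Omega$ have $r'=\Theta(\eta^{-2}\log n)$ rows of independent uniform $\pm1/\sqrt{r'}$ entries. Whp, $|\ip{\Omega z}{\Omega z'}-\ip z{z'}|\le\eta\|z\|\|z'\|$ for all $z,z'\in X$.
\end{lemma}

\begin{lemma}[\cite{Bar96,MPX13}]\label{L-ldd}
Given $\Delta>0$, in $\Ot(m+n)$ time one can sample a spanning forest of rooted trees of weighted depth at most $\Delta$, such that each edge $e$ joins two different trees with probability $O(\ell(e)\log n/\Delta)$.
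\end{lemma}

\begin{lemma}[\cite{KRS23,Kad26}]\label{L-old}
For every integer $k\ge1$, a cycle of length at most $4kg/3$ can be found in $\Ot(m+n^{1+1/k})$ time.
\end{lemma}

\section{Technical overview}
\paragraph{Regular unweighted graphs.}
Suppose that $G$ is $D$-regular and has a triangle, and that we want a cycle of length at most $2k+1$. If $D^k\gg n$, any BFS finds one. Otherwise, testing every two-edge path $w,v,u$ for an edge $(u,w)$ takes $nD^2$ time. The bottleneck is therefore the case in which $\Gamma=n/D^k$ is small.

Let $A$ be the random walk matrix, and let $\phi_u$ be row $u$ of $nA^k$. Suppose that a BFS from $w$ would find no cycle of length at most $2k+1$, and let $\psi$ be supported on the vertices at distance $k$ from $w$. Then $\ip\psi{\phi_u}=0$ for every neighbor $u$ of $w$, since otherwise $w$ lies on a closed walk of odd length $2k+1$. We show that $\psi$ can be chosen so that $\ip\psi{\phi_u}$ is close to $1$, with mean squared error $\theta$, over the vertices $u$ at distance two from $w$. The proof uses only that $nA^2-\one\one^T$ is positive semidefinite.

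These vectors are short enough to be projected to about $\Gamma^2/\theta^2$ dimensions, where each $w$ can learn its vector from a few samples. A vertex that fails to do so is a good source for a BFS. Otherwise we have a low-rank matrix that is large on edges and small on most two-edge paths. Triangles through $v$ are then among the few large entries of a $D\times D$ submatrix, and fast matrix multiplication finds these entries in less than $D^2$ time.

\paragraph{Weighted graphs.}
We round the lengths to small integers and cut a shortest cycle into a constant number of paths from a small family. We then regularize the family, so that it looks like a cyclically layered regular graph. If the cycle splits into two parts that can both be enumerated, we meet in the middle. Otherwise it behaves like a triangle whose sides are paths, and the argument above applies. One new difficulty is that paths, unlike edges, can overlap. We control overlaps by keeping a set of vertices that is known to meet the cycle, and replacing it by a smaller set whenever many paths share a vertex.

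\section{Weighted girth approximation algorithm}\label{S-alg}
\noindent\textbf{Reminder of Theorem~\ref{T-main}.} \emph{For $k\ge3$ and $0<\gamma<\gamma_k$, stretch $\frac{2k+1}{3}+\eps$ is achievable whp in $\Ot(m+n^{1+2/(k+\gamma)})$ time.}
\medskip

Fix $\kappa\in(0,1]$ and $\omega'>\omega(\kappa)$ such that the bound on $\gamma$ still holds when $\gamma^*$ is replaced by
\[
\gamma'=\frac{\kappa-2(\omega'-2)}{2(\omega'-1)}.
\]
Let $N=k+\gamma$ and $d=n^{1/N}$, so that $n^{1+2/(k+\gamma)}=d^{N+2}$. Since $\gamma$ may be increased slightly, it suffices to spend time $\lesssim d^{N+2}$ in addition to $\Ot(m)$. The algorithm has an initialization and three phases. Lemmas~\ref{L-round}, \ref{L-trees} and~\ref{L-reg} adapt standard techniques and are proved in Appendix~\ref{A}.

\paragraph{Initialization.}
\begin{lemma}\label{L-round}
Let $c$ be a constant. Suppose that stretch $c$ is achievable whp in time $T$ in loopless multigraphs with at most $n$ vertices and $m$ edges, positive integer lengths, and known girth $g=O(\log n)$. Then stretch $c+\eps$ is achievable whp for non-negative real lengths in $\Ot(T+m+n^{1+1/k})$ time.
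\end{lemma}

From now on $G$ is such a multigraph, $C$ is a shortest cycle, and $\Lambda=(2k+1)g/3$. Call a vertex $u$ \emph{clean} if the union of all closed walks through $u$ of length at most $\Lambda$ is a tree, and \emph{dirty} otherwise. If $u$ is clean, this tree contains every walk from $u$ of length at most $\Lambda/2$.

It suffices to find one dirty vertex $u$. Indeed, compute a shortest paths tree from $u$. Some closed walk through $u$ of length at most $\Lambda$ uses a non-tree edge $e=(v,w)$. Then $\delta(u,v)+\ell(e)+\delta(w,u)\le\Lambda$, so $e$ closes a cycle of length at most $\Lambda$. We find such an edge in $\Ot(m+n)$ time. To \emph{report} a vertex means to do this and stop.

\paragraph{Phase 1: cycles with a long edge.}
\begin{lemma}\label{L-trees}
Let $h\ge1$ be a constant integer and let $0<\varrho\le\Lambda/(2h)$. Whp, in $\Ot(m+n^{1+1/h})$ time we either find a cycle of length at most $\Lambda$, or compute rooted trees in $G$ of depth at most $h\varrho$ and total size $\Ot(n^{1+1/h})$, and assign a \emph{home tree} to each vertex. Every path of length at most $\varrho$ is contained in the home tree of one of its endpoints.
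\end{lemma}

We take $h=\lfloor(2k+1)/3\rfloor$ and $\varrho=g/2$. For $k\ge3$ we have $h\ge(2k+1)/4$, and hence $1/h<2/N$. For each edge $e$ and the home tree of each of its endpoints, we check whether $e$ closes a cycle of length $g$ with the tree, and if so we return it. Each check takes $\Ot(1)$ time, since the depth is $O(\log n)$. If $M(C)\ge g-\varrho$, some check succeeds.

\paragraph{Phase 2: reduction to uniform systems.}
A \emph{piece} is a non-empty vertical path of length at most $\varrho$ in one of the trees, traversed in either direction and regarded as a walk in $G$. There are $\Ot(n^{1+1/h})$ pieces.

A \emph{system} is a sequence $Z_0,\dots,Z_{q-1}$ of sets of pieces, with $2\le q\le8$ and indices modulo $q$, that satisfies two conditions. First, all pieces of $Z_i$ have the same length $\ell_i$, and $\sum_i\ell_i=g$. Second, whenever a piece of $Z_i$ ends where a piece of $Z_{i+1}$ starts, their concatenation is non-backtracking.

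A \emph{closed lap} is a closed walk $P_0P_1\cdots P_{q-1}$ with $P_i\in Z_i$. It cannot lie in a tree, so all its vertices are dirty. The \emph{layer} $L_i$ is the set of first vertices of the pieces of $Z_i$. A system is \emph{uniform} if, for every $i$:
\begin{itemize}
\item[(U1)] $Z_i\neq\emptyset$, and the set of last vertices of its pieces is $L_{i+1}$;
\item[(U2)] each vertex of $L_i$ starts $\approx|Z_i|/|L_i|$ pieces of $Z_i$, and each vertex of $L_{i+1}$ ends $\approx|Z_i|/|L_{i+1}|$ of them;
\item[(U3)] each vertex of $G$ lies on $\lesssim|Z_i|/|L_0|$ pieces of $Z_i$.
\end{itemize}

\begin{lemma}\label{L-reg}
Given a system with $L_0\subseteq S$, in time $\lesssim n+\sum_i|Z_i|$ we can compute $\lesssim1$ uniform subsystems and a set $S'$ of at most $|S|/2^{\sqrt{\log n}}$ vertices, such that every closed lap meets $S'$ or belongs to one of the subsystems.
\end{lemma}

We start with $S=V$ and repeat the following \emph{round} until $S=\emptyset$.
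\begin{enumerate}
\item Choose $\Theta(\log n)$ independent uniformly random orientations of the edges.
\item For each orientation and each sequence $\ell_0,\dots,\ell_{q-1}$ of positive integers with sum $g$ and $2\le q\le8$, form a system. The set $Z_i$ consists of the pieces of length $\ell_i$ whose first and last edges are traversed according to the orientation. In $Z_0$ we keep only the pieces that start in $S$. The orientation rules out backtracking between pieces.
\item Apply Lemma~\ref{L-reg} to each system, and pass the uniform subsystems to Phase~3.
\item Replace $S$ by the union of the sets $S'$.
\end{enumerate}

\paragraph{Phase 3: solving a uniform system.}
To \emph{solve} a system means to report a dirty vertex or to conclude correctly that there is no closed lap.

\begin{lemma}\label{L-solve}
Each uniform system produced in Phase 2 can be solved whp in time $\lesssim d^{N+2}$.
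\end{lemma}

We first analyze the algorithm assuming this lemma.

\begin{lemma}\label{L-time}
Apart from $\Ot(m)$, the algorithm whp takes time $\lesssim d^{N+2}$.
\end{lemma}
\begin{proof}
Phase 1 takes $\Ot(m+n^{1+1/h})$ time. A round forms polylogarithmically many systems, so it at least halves $|S|$. Hence there are $O(\log n)$ rounds and $\lesssim1$ uniform systems in total, and Lemmas~\ref{L-reg} and~\ref{L-solve} bound the time spent on them. At most one vertex is reported.
\end{proof}

\begin{lemma}\label{L-corr}
Whp the algorithm returns a cycle of length at most $\Lambda$.
\end{lemma}
\begin{proof}
If Phase 1 returns no cycle, then $M(C)<g/2$. Suppose that $S$ contains a vertex $z\in C$ at the start of a round, as it does initially. Starting from $z$, the cycle $C$ consists of a path, an edge and another path, each of length at most $g/2$. Each of the three lies in a tree, and a tree path consists of at most two vertical paths. So $C$ is a concatenation of at most five pieces, the first of which starts at $z$.

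A random orientation agrees with the first and last edges of these pieces with constant probability. Thus whp $C$ is a closed lap of one of the systems. If it belongs to a uniform subsystem, a dirty vertex is reported. Otherwise $C$ meets the new set $S$. Since $S$ would eventually become empty, a dirty vertex is reported in some round.
\end{proof}

The rest of the section proves Lemma~\ref{L-solve}. Sections~\ref{S-count}--\ref{S-filter} are valid for every $k\ge2$.

\subsection{Counting walks}\label{S-count}
Fix a uniform system. Reversing every piece and the order of the sets gives a uniform system with the same layers and the same $L_0$. Everything below applies to this \emph{reverse} as well.

A \emph{route} $R$ from layer $i$ to layer $j$ is a sequence $Z_i,Z_{i+1},\dots,Z_{j-1}$, which may wrap around a constant number of times. A \emph{lap} is a route that goes around exactly once. An \emph{$R$-walk} is a concatenation of one piece from each set of $R$. It is non-backtracking, and the lengths $\ell_i$ determine its division into pieces. Let $\lambda(R)$ be its length multiplied by $3/g$. Thus a lap has $\lambda=3$, and $\Lambda/2$ corresponds to $\lambda=k+\frac12$. Define
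\[
y_i=N-\log_d|L_i|\ge0,\qquad x(Z_i)=\log_d\frac{|Z_i|}{\sqrt{|L_i||L_{i+1}|}}\ge0,
\]
and let $x(R)$ be the sum of $x$ over the sets of $R$.

Statements about exponents hold up to an additive $O(1/\sqrt{\log n})$. We omit this term, and the algorithm's tests allow for it. Every contradiction below has a constant margin. By (U2) and (U3) we have $y_i\le y_0$, and the numbers of $R$-walks have the following logarithms to base $d$:
\begin{equation}\label{e-count}
\begin{array}{ll}
\text{starting at a given vertex of }L_i: & x(R)+(y_i-y_j)/2,\\
\text{ending at a given vertex of }L_j: & x(R)+(y_j-y_i)/2,\\
\text{in total:} & N+x(R)-(y_i+y_j)/2,\\
\text{through a given vertex of }G: & \text{at most }\ y_0+x(R)-(y_i+y_j)/2.
\end{array}
\end{equation}
The last line holds because all pieces in a given position extend to about the same number of $R$-walks.

Let $P$ be a route from $i$ to $t$, and let $B$, from $s$ to $t$, be a non-empty final segment of $P$. A \emph{fold} from $u\in L_i$ is a pair $(Q,Q')$, where $Q$ is a $P$-walk from $u$ and $Q'$ is a $B$-walk with the same last vertex. Its \emph{tip} is the first vertex of $Q'$. Let $f_u(z)$ be the number of folds from $u$ with tip $z\in L_s$.

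\begin{lemma}\label{L-count}
Let $u\in L_i$ be clean. If $R$ is a route from $i$ to $j$ with $\lambda(R)\le k+\frac12$, then distinct $R$-walks from $u$ have distinct last vertices, and
\begin{equation}\label{e-F}
x(R)+(y_i+y_j)/2\le N.
\end{equation}
If $P,B$ are as above and $\lambda(P)+\lambda(B)\le k+\frac12$, then
\begin{gather}
\log_d\sum_zf_u(z)^2\le x(P)+x(B)+y_0+(y_i-y_s)/2-y_t,\label{e-sq}\\
x(P)+x(B)+(y_i+y_s)/2+y_t-y_0\le N.\label{e-R}
\end{gather}
\end{lemma}
\begin{proof}
All the walks involved lie in one tree, which we root at $u$. There they are determined by their endpoints. So there are at most $|L_j|$ $R$-walks from $u$, which gives~\eqref{e-F}.

Consider folds $(Q_1,Q_1')$ and $(Q_2,Q_2')$ with the same tip $z$. The walks $Q_1,Q_2$ descend from the root to the same depth. The paths $Q_1',Q_2'$ start at $z$, have equal lengths, and end at equal depths. Hence they ascend equally far and have the same highest vertex. This vertex is an ancestor of the last vertex of $Q_1$, so it lies on both $Q_1$ and $Q_2'$.

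The pair $(Q_1,Q_2')$ determines the endpoints of all four walks, and therefore both folds. We can thus count pairs of folds with a common tip by choosing $Q_1$, one of its $O(\log n)$ vertices, and a $B$-walk through that vertex. By~\eqref{e-count} this gives~\eqref{e-sq}.

Finally, \eqref{e-count} gives $\log_d\sum_zf_u(z)=x(P)+x(B)+(y_i-y_s)/2$. Substituting into $(\sum_zf_u(z))^2\le|L_s|\sum_zf_u(z)^2$ gives~\eqref{e-R}.
\end{proof}

Call a route from $i$ to $j$ \emph{cheap} if $x(R)-(y_i+y_j)/2\le2$. Its walks can be listed in time $\lesssim d^{N+2}$. Phase 3 begins with two tests.
\begin{itemize}
\item[(T1)] If a route of the system or its reverse satisfies the length condition for~\eqref{e-F} or~\eqref{e-R} but violates the inequality, report any vertex of its first layer.
\item[(T2)] If some lap is a concatenation of two cheap routes, list the walks of both and match their endpoints by sorting. This finds a closed lap if there is one.
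\end{itemize}
We may assume that neither test applies. Then we can use~\eqref{e-F} and~\eqref{e-R} freely, and the complement in a lap of a cheap route is not cheap.

\subsection{Separating sides from corners}
Take three distinct layers $a,b,c$, in this cyclic order, one of which is layer $0$. They cut a lap into three routes $Z_{ab},Z_{bc},Z_{ca}$, the \emph{sides}. The \emph{corner} at a layer is the concatenation of the two sides that meet there. Write $\Pi=Z_{bc}Z_{ca}$ for the corner at $c$, and define $e_c$ by
\[
x(\Pi)=2+e_c+(y_a+y_b)/2.
\]
Then there are $\approx d^{N+2+e_c}$ $\Pi$-walks. Define $e_a,e_b$ in the same way. If no corner is cheap, we call $a,b,c$ a \emph{hard triangle}; in this case $e_a,e_b,e_c\ge0$. Summing over the corners shows that a lap has $x=3+\xi$, where
\begin{equation}\label{e-xi}
2\xi=e_a+e_b+e_c+y_a+y_b+y_c.
\end{equation}
Every corner has $x\ge2$. So every side has $x\le1+\xi$, and has $\lesssim d^{N+1+\xi}$ walks.

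A \emph{probe} is a route $P=YB$ that starts at $a$ and consists of whole sides, the last of which is $B$, such that
\[
\lambda(P)\le k-1,\qquad\lambda(P)+\lambda(B)\le k+\tfrac12,\qquad\lambda(\Pi Y)\le k+\tfrac12.
\]
The route $Y$ may be empty. If $B$ goes from $s$ to $t$, the \emph{cost} of the probe is
\begin{equation}\label{e-chi}
\chi=2\gamma+e_c-2\bigl(x(P)-(k-1)\bigr)+y_0-y_a-y_b-y_s-y_t.
\end{equation}

Let $\mathbf Y(u,z)$ be the fraction of $Y$-walks from $u$ that end at $z$, and define $\mathbf B$ likewise. Both matrices are row-stochastic. Let $H=|L_t|\mathbf B\mathbf B^T$, and for $u\in L_a$ let $\phi_u$ be row $u$ of $\mathbf YH$. For $w\in L_b$, let $\Pi_w$ be the distribution of the last vertex of a uniformly random $\Pi$-walk from $w$. We write $u\to w$ for a walk of a side from $u$ to $w$. The next lemma is our main tool.

\begin{lemma}\label{L-sep}
There are explicit numbers $\Phi,\Psi$ with $\Phi\Psi\approx d^{\chi-2e_c}$ such that $\|\phi_u\|^2\le\Phi$ for every clean $u\in L_a$, and the following holds. For every clean $w\in L_b$ and every $\theta>0$, some vector $\psi_w$ satisfies
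\begin{enumerate}
\item[(i)] $\|\psi_w\|^2\le\Psi/\theta$;
\item[(ii)] $\EE_{u\sim\Pi_w}(1-\ip{\psi_w}{\phi_u})^2\le\theta$;
\item[(iii)] $\ip{\psi_w}{\phi_u}=0$ whenever there is a $Z_{ab}$-walk $u\to w$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{e-count}, $\phi_u(z)\approx|L_t|\,f_u(z)\,d^{-x(P)-(y_a-y_t)/2}\,d^{-x(B)-(y_s-y_t)/2}$. By~\eqref{e-sq} we can therefore take
\[
\log_d\Phi=2N-x(P)-x(B)+y_0-y_a/2-3y_s/2-y_t.
\]
Fix a clean $w$, and let $\mu(z)=\EE_{u\sim\Pi_w}\mathbf Y(u,z)$. By Lemma~\ref{L-count}, at most one $\Pi Y$-walk goes from $w$ to $z$. So $\mu(z)\le\Psi$ for all $z$, where
\[
\log_d\Psi=-x(\Pi Y)-(y_b-y_s)/2=-2-e_c-x(Y)-y_a/2-y_b+y_s/2.
\]
The two exponents add up to $\chi-2e_c$.

For every vector $\alpha$, the Cauchy--Schwarz inequality gives
\[
\alpha^TH\alpha=|L_t|\,\|\mathbf B^T\alpha\|^2\ge(\one^T\mathbf B^T\alpha)^2=(\one^T\alpha)^2.
\]
Let $D$ be the diagonal matrix with entries $\sqrt{\mu(z)}$. Let $\rho$ be the solution of
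\begin{equation}\label{e-ridge}
(DHD+\theta I)\rho=D\one,
\end{equation}
and set $\psi_w=D\rho$. Multiplying~\eqref{e-ridge} by $\rho^T$ gives
\[
\theta\|\rho\|^2=\one^T\psi_w-\psi_w^TH\psi_w\le\one^T\psi_w-(\one^T\psi_w)^2\le1/4.
\]
Since $\|\psi_w\|^2\le\Psi\|\rho\|^2$, this proves (i).

By~\eqref{e-ridge}, $D(\one-H\psi_w)=\theta\rho$. Also $\ip{\psi_w}{\phi_u}=\sum_z\mathbf Y(u,z)(H\psi_w)(z)$. Jensen's inequality now gives (ii):
\[
\EE_{u\sim\Pi_w}(1-\ip{\psi_w}{\phi_u})^2\le\sum_z\mu(z)\bigl(1-(H\psi_w)(z)\bigr)^2=\theta^2\|\rho\|^2\le\theta.
\]

For (iii), suppose that $u\to w$ and $\psi_w(z)\phi_u(z)\ne0$ for some $z$. Since $\mu(z)>0$, there is a $\Pi Y$-walk from $w$ to $z$. Since $\phi_u(z)\ne0$, there is a fold $(Q,Q')$ from $u$ with tip $z$. Concatenate $u\to w$, the $\Pi Y$-walk and $Q'$. The result is a walk of a route, so it is non-backtracking. It has the same endpoints as $Q$ and is longer by $g$, so the two walks cannot lie in a common tree. But together they form a closed walk through $w$ of length $(3+2\lambda(P))g/3\le\Lambda$. This contradicts the assumption that $w$ is clean.
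\end{proof}

\subsection{Finding closed laps}\label{S-filter}
\begin{lemma}\label{L-filter}
Suppose that each side of a hard triangle has $\lesssim d^{N+1+\zeta}$ walks, where $0\le\zeta\le\frac12$, and that there is a probe of cost $\chi\le2\gamma'(1-\zeta)$. Then the system can be solved whp in time $\lesssim d^{N+2}$.
\end{lemma}
\begin{proof}
List the walks of the three sides, and let $W$ be their number. Let $T_w$ be the number of $\Pi$-walks from $w$, and $T=\sum_wT_w\approx d^{N+2+e_c}$. Set
\[
K=d^{(1-\zeta)/(\omega'-1)}\le d,\qquad\theta=d^{-e_c}K^{2-\omega'}=o(1).
\]
Then $\Phi\Psi/\theta^2\approx d^\chi K^{2(\omega'-2)}\lesssim K^\kappa$, by the definition of $\gamma'$. Choose an integer $r\ge\Phi\Psi/\theta^2$ with $r\approx K^\kappa$. Divide the vectors $\phi_u$ by $\sqrt\Phi$ and multiply the vectors $\psi_w$ by $\sqrt\Phi$. For clean vertices we now have $\|\phi_u\|\le1$ and $\|\psi_w\|^2\le\theta r$. We solve the system in time
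\begin{equation}\label{e-time}
\lesssim WK^{\omega'-1}+nr^2+\theta TK^{\omega'-2},
\end{equation}
and each of these terms is $\lesssim d^{N+2}$.

\emph{Step 1: projection.} Take $\Omega$ from Lemma~\ref{L-jl} with $\eta=1/(2\sqrt r)$, and compute all the vectors $\hat\phi_u=\Omega\phi_u/\sqrt2$. This takes $\Ot(Wr)$ time, because $\mathbf YH$ is a product of $O(1)$ matrices with at most $W$ non-zero entries each. If some $\|\hat\phi_u\|>1$, then $\|\phi_u\|>1$, and we report $u$. Otherwise $\|\phi_u\|\le2$ for all $u$. For clean $w$, the vector $\hat\psi_w=\sqrt2\,\Omega\psi_w$, which we do not compute, then satisfies
\[
\|\hat\psi_w\|^2\le4\theta r,\qquad|\ip{\hat\psi_w}{\hat\phi_u}-\ip{\psi_w}{\phi_u}|\le\sqrt\theta\quad\text{for all }u.
\]
For each $w\in L_b$, initialize $U_w=\{u\in L_a:u\to w\}$. We repeat Steps 2--4 for $\Theta(\log n)$ iterations, on the vertices $w$ with $U_w\ne\emptyset$.

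\emph{Step 2: learning.} A random \emph{example} $(u,o)$ for $w$ is drawn as follows. With probability $1/2$, $u\sim\Pi_w$ and $o=1$. Otherwise $u$ is uniform in $U_w$ and $o=0$. Prefix sums allow us to draw one in $\Ot(1)$ time. The \emph{loss} of a vector $\pi$ is $\EE(\ip\pi{\hat\phi_u}-o)^2$. For clean $w$, the loss of $\hat\psi_w$ is at most $\frac12\cdot4\theta+\frac12\theta\le3\theta$.

Starting from $\pi=0$, perform $r$ updates $\pi\gets\pi-\frac12\Delta\hat\phi_u$ on fresh examples, where $\Delta=\ip\pi{\hat\phi_u}-o$. Let $\pi_w$ be the value of $\pi$ before a uniformly random update. Over all $w$, this takes $\Ot(W+nr^2)$ time. We follow the standard analysis of this rule~\cite{CLW96}. With $\Delta^*=\ip{\hat\psi_w}{\hat\phi_u}-o$, an update increases $\|\pi-\hat\psi_w\|^2$ by at most
\[
-\Delta(\Delta-\Delta^*)+\Delta^2/4\le-\Delta^2/2+(\Delta^*)^2.
\]
Summing over the updates, the expected loss of $\pi_w$ is at most $6\theta+2\|\hat\psi_w\|^2/r\le14\theta$. Define $F(w,u)=1-\ip{\pi_w}{\hat\phi_u}$. For clean $w$, the loss is at most $28\theta$ with probability at least $1/2$. In that case
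\begin{equation}\label{e-good}
\EE_{u\sim\Pi_w}F(w,u)^2\le56\theta,\qquad F(w,u)\ge\tfrac12\text{ for at least half of the }u\in U_w.
\end{equation}

\emph{Step 3: norm estimation.} For a $Z_{bc}$-walk $w\to v$, let $F_{wv}$ be the vector of the values $F(w,u)$ over all $Z_{ca}$-walks $v\to u$. Note that $F(w,u)=\ip{(1,-\pi_w)}{(1,\hat\phi_u)}$. So a linear combination of the coordinates of $F_{wv}$ is the inner product of $(1,-\pi_w)$ with a vector that does not depend on $w$. By Lemma~\ref{L-jl} with $\eta=1/3$, in $\Ot(Wr)$ time we obtain numbers $\nu_{wv}$ with $\|F_{wv}\|^2\le\nu_{wv}\le2\|F_{wv}\|^2$.

We skip $w$ in this iteration if $\sum_{w\to v}\nu_{wv}>112\theta T_w$. A vertex that satisfies~\eqref{e-good} is not skipped, and the remaining numbers $\nu_{wv}$ sum to $O(\theta T)$.

\emph{Step 4: recovery.} Suppose that a vector has squared norm at most $\nu$, where $\nu\ge1$. Its coordinates of value at least $1/2$ can be found from $\Ot(\nu)$ linear combinations, as follows (cf.~\cite{CCF04,Pag13}). Give the coordinates random signs and throw them into $\Theta(\nu\log n)$ random buckets. For each bucket and each bit position, take the signed sum of the coordinates in the bucket whose index has a $1$ in that position.

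Fix a coordinate of value at least $1/2$. The contribution of the other coordinates to each sum of its bucket has second moment at most $\nu$ divided by the number of buckets. By Chebyshev's inequality and a union bound, with probability at least $1/2$ all these contributions are below $1/4$ in absolute value. Comparing the absolute values of the sums with $1/4$ then spells out its index. After $O(\log n)$ repetitions we have $\Ot(\nu)$ candidates, which whp include all the required coordinates.

For each $v\in L_c$, let $W_v$ be the number of walks $v\to u$. Group the remaining walks $w\to v$ by the least power of two $\nu\ge\max(1,\nu_{wv})$. There are $O(\log n)$ groups, since $\|\pi_w\|\le r$. If a group $J$ has fewer than $K$ members, take all of its at most $KW_v$ pairs $(w,u)$ as candidates.

Otherwise, use the same buckets and signs for all members of $J$. The required sums are the entries of a product of a $|J|\times\Ot(r)$ matrix and an $\Ot(r)\times\Ot(\nu)$ matrix. We build these matrices in $\Ot(r(|J|+W_v+\nu))$ time. We multiply them in blocks of shape $K\times K^\kappa\times K$, in time
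\[
\lesssim\lceil|J|/K\rceil\lceil\nu/K\rceil K^{\omega'}=O\bigl(|J|(\nu+K)K^{\omega'-2}\bigr).
\]
Over all $v$ and all groups, $\sum|J|\le W$ and $\sum|J|\nu=O(W+\theta T)$. So the time is within~\eqref{e-time}.

For each candidate $(w,u)$, look up whether there is a walk $u\to w$. If so, we have a closed lap and report $w$. If none is found, then for each $w$ that was not skipped we remove from $U_w$ all $u$ with $F(w,u)\ge1/2$, in $\Ot(Wr)$ total time. Whp no closed lap uses a removed pair.

\emph{Conclusion.} By~\eqref{e-good}, whp $U_w$ ends up empty for every clean $w$. If some $U_w$ is non-empty, we report $w$. If all are empty, there is no closed lap. Fixed-point arithmetic with $O(\log n)$ bits suffices throughout: all numbers are polynomially bounded, and the updates of Step 2 are non-expansive, so rounding errors stay below any desired inverse polynomial.
\end{proof}

\subsection{Choosing a probe}
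\begin{lemma}\label{L-probe}
Let $k\ge3$, and suppose that neither (T1) nor (T2) applies. Then the system or its reverse has a hard triangle with $\xi\le\gamma$ and a probe with $\chi\le3\gamma$. If $k\notin\{3,5,8\}$, then moreover $\chi\le2\gamma-\xi$.
\end{lemma}
\begin{proof}
Every $Z_i$ is cheap, since $1/h<2/N$. Let $i\in\{1,\dots,q-1\}$ be the largest index for which the route from $0$ to $i$ is cheap. Since (T2) does not apply, $i\le q-2$. The layers $0,i,i+1$ form a hard triangle: the corner at $i$ is not cheap by maximality, and the other two corners are complements of cheap routes. By reversing the system if necessary, we may name these layers $a,b,c$ in any order. We distinguish three cases, in each of which $j\ge1$. Recall that $y_0\le y_a+y_b+y_c$.

\emph{Case 1: $k=3j$.} Applying~\eqref{e-F} to $j$ laps gives $\xi\le\gamma$. Let $Z_{ca}$ be a longest side, with $e_c\le e_a$. Then $e_c\le\xi$ by~\eqref{e-xi}. Let $P$ be $j-1$ laps followed by $Z_{ab}Z_{bc}$. We have $\lambda(P)\le k-1$, $\lambda(B)\le3/2$ and $\lambda(\Pi Y)=k$, so $P$ is a probe. Also $x(P)\ge k-1+(j-1)\xi$ and $t=c$. Hence $\chi\le2\gamma+(3-2j)\xi$. This is at most $3\gamma$, and at most $2\gamma-\xi$ if $j\ge2$.

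\emph{Case 2: $k=3j+1$.} Every side has $\lambda\le3/2$. Otherwise the opposite corner has $\lambda<3/2$, and applying~\eqref{e-F} to $j$ laps followed by this corner gives $3j+2\le N$, which is false. Some side has $x\ge1$, and applying~\eqref{e-F} to $j$ laps followed by this side gives $\xi\le\gamma$.

Let $e_c$ be the smallest of $e_a,e_b,e_c$, so that $e_c\le\xi$, and let $P$ be $j$ laps. We have $\lambda(P)=k-1$, $\lambda(B)\le3/2$ and $\lambda(\Pi Y)=k-1+\lambda(Z_{bc})$, so $P$ is a probe. Since $x(P)=k-1+j\xi$ and $s=c$, we get $\chi\le2\gamma+(1-2j)\xi\le2\gamma-\xi$.

\emph{Case 3: $k=3j+2$.} Let $Z_{ab}$ be a shortest side, and let $Z_{ca}$ be the shorter of the other two. Then $\lambda(Z_{ab})\le1$. Suppose that $\lambda(Z_{ab})<1/2$. Then
\begin{equation}\label{e-short}
\lambda(Z_{ca})+2\lambda(Z_{ab})\le\tfrac12\bigl(3-\lambda(Z_{ab})\bigr)+2\lambda(Z_{ab})<9/4.
\end{equation}
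So~\eqref{e-R} applies to $j$ laps followed by $Z_{ca}Z_{ab}$, with final segment $Z_{ab}$. We have $x(Z_{ca}Z_{ab})\ge2$ and $x(Z_{ab})=1+\xi-e_c-(y_a+y_b)/2$. Thus the left side of~\eqref{e-R} is at least $3j+3+(j+1)\xi-e_c-y_0$. By~\eqref{e-xi} this is at least $k+1>N$, a contradiction.

Hence $1/2\le\lambda(Z_{ab})\le1$, and $j$ laps followed by $Z_{ab}$ form a probe $P$, with $s=a$ and $t=b$. Substituting $2x(Z_{ab})=2+e_a+e_b-e_c+y_c$ into~\eqref{e-chi} gives
\begin{equation}\label{e-case3}
\chi\le2\gamma+2e_c-e_a-e_b-2j\xi.
\end{equation}
Applying~\eqref{e-F} to $\Pi Y$ gives $e_c+j\xi\le\gamma$, so $\xi,e_c\le\gamma$. Since $e_c\le2\xi$, we get $\chi\le2\gamma+e_c\le3\gamma$. For $j\ge3$ we get $\chi\le2\gamma+(4-2j)\xi\le2\gamma-\xi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L-solve}]
If neither (T1) nor (T2) applies, use Lemma~\ref{L-probe} and then Lemma~\ref{L-filter} with $\zeta=\xi$. If $k\notin\{3,5,8\}$, then $\chi\le2\gamma-\xi\le2\gamma'(1-\xi)$, because $\gamma<\gamma'\le1/2$. Otherwise $\gamma<2\gamma'/(3+2\gamma')$, and so $\chi\le3\gamma\le2\gamma'(1-\gamma)\le2\gamma'(1-\xi)$.
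\end{proof}

Lemmas~\ref{L-round}, \ref{L-time} and~\ref{L-corr} now prove Theorem~\ref{T-main}.

\section{Girth approximation with stretch below 2}
In this section $k=2$, so $N=2+\gamma$ and $\Lambda=5g/3$. A side $Z_{ab}$ with $1/2\le\lambda(Z_{ab})\le1$ is a probe by itself, and its cost satisfies~\eqref{e-case3} with $j=0$.

\subsection{Unweighted graphs}
\noindent\textbf{Reminder of Theorem~\ref{T-unw}.} \emph{In unweighted graphs, stretch $5/3$ is achievable whp in $O(n^{1.891})$ time.}

\begin{proof}
If $m\ge2n^{3/2}$, read only $\lceil2n^{3/2}\rceil$ edges and repeatedly delete vertices of degree below $2\sqrt n$. The remaining graph is non-empty, and a BFS of depth two in it finds a cycle of length at most $4$. So assume that $m<2n^{3/2}$.

For every integer $i\ge2$, the algorithm of Dahlgaard, Knudsen and St\"ockel~\cite{DKS17} finds a cycle of length at most $2\lceil g/2\rceil+2\lceil g/(2i-2)\rceil$ in $\Ot(n^{2-1/i})$ time. We run it with $i=5$. The bound is $6,8,8$ for $g=4,5,6$, and at most $(5g+11)/4$ in general. So it is at most $5g/3$ for all $g\ge4$.

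For $g=3$, run Phases 2 and 3 with the edges, in both directions, as the pieces. Every non-empty system consists of three sets of size $O(n^{3/2})=O(d^{N+1+\gamma/2})$, and these sets are cheap. If (T2) does not apply, they are the sides of a hard triangle. Let $e_c$ be the smallest of $e_a,e_b,e_c$. Then $Z_{ab}$ is a probe, and $\chi\le2\gamma$ by~\eqref{e-case3}. Lemma~\ref{L-filter} applies with $\zeta=\gamma/2$, provided that $\gamma\le\gamma'(1-\gamma/2)$.

This holds for $\gamma'\ge0.28$ and $\gamma=0.245$, which gives $1+2/N<1.891$. (Using only Lemma~\ref{L-mm}(a), take $\gamma'\ge0.198$ and $\gamma=0.18$, which gives $1+2/N<1.918$.) The proofs of Lemmas~\ref{L-time} and~\ref{L-corr} apply with the three edges of a triangle as its pieces. We obtain a cycle of length at most $5$, and return the shortest cycle found.
\end{proof}

\subsection{Weighted graphs}
\noindent\textbf{Reminder of Theorem~\ref{T-w2}.} \emph{If $m\le n^{2-\beta}$ with $0<\beta\le1/2$, then stretch $5/3+\eps$ is achievable whp in $O(n^{2-\beta/14})$ time.}

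\begin{proof}
Take $\gamma'\ge0.19$ and $\gamma=2\beta/(13-\beta)\le0.08$. Then $\beta N=13\gamma$ and $d^{N+2}=n^{2-\beta/13}$. Run the algorithm of Section~\ref{S-alg} with $h=2$ and $\varrho=5g/12$, and add to the pieces all edges shorter than $7g/12$. There are $\Ot(n^{2-\beta})$ pieces.

Phase 1 succeeds if $M(C)\ge7g/12$. Otherwise, from any vertex of $C$, take a maximal subpath of length at most $\varrho$ and then one more edge. Doing this at most twice leaves a path shorter than $\varrho$. So $C$ consists of at most eight pieces, and Lemmas~\ref{L-time} and~\ref{L-corr} apply once we can solve a uniform system. Assume that neither (T1) nor (T2) applies.

Every set has $\lambda(Z_i)\le7/4$. Hence there is a layer $j\ne0$ such that the routes from $0$ to $j$ and from $j$ to $0$ both have $\lambda\le5/2$. One of them is not cheap, so~\eqref{e-F} gives $y_0\le\gamma$. It follows that $x(Z_i)\le(1-\beta)N+y_0\le2-11\gamma$ for all $i$, and that~\eqref{e-R} implies
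\begin{equation}\label{e-R2}
x(P)+x(B)\le2+2\gamma\qquad\text{whenever }\lambda(P)+\lambda(B)\le5/2.
\end{equation}

We claim that every route $R$ with $\lambda(R)\le3/2$ has $x(R)\le2-7\gamma/3$. We may assume that $x(R)\ge2-10\gamma$. Cut $R$ at the layer closest to its middle, as measured by $x$. Both parts have $x\ge(x(R)-2+11\gamma)/2>0$. After reversing if necessary, the second part has $\lambda\le3/4$. Then~\eqref{e-R2} gives $x(R)+(x(R)-2+11\gamma)/2\le2+2\gamma$, which is the claim.

In the lap from layer $0$, choose a set $Z_i$ such that the routes before and after it both have $\lambda\le3/2$. These two routes and $Z_i$ all have $x\le2-7\gamma/3$, so they are cheap. Since (T2) does not apply, none of them is empty, and they are the sides of a hard triangle. Every corner has $x\ge2$, so every side has $x\ge7\gamma/3$.

Name the sides as in Case 3 of Lemma~\ref{L-probe}. If $\lambda(Z_{ab})<1/2$, then by~\eqref{e-short} we may apply~\eqref{e-R2} with $P=Z_{ca}Z_{ab}$ and $B=Z_{ab}$. This gives $2+7\gamma/3\le2+2\gamma$, which is false. Hence $Z_{ab}$ is a probe, and every corner has $\lambda\le5/2$.

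Now~\eqref{e-F} gives $e_c+y_a+y_b\le\gamma$, and likewise for the other corners. So $\xi\le3\gamma/2\le0.12$, and~\eqref{e-case3} gives $\chi\le4\gamma\le0.32<2\gamma'(1-\xi)$. Lemma~\ref{L-filter} with $\zeta=\xi$ solves the system.
\end{proof}

\appendix
\section{Rounding, trees and regularization}\label{A}

\subsection{Proof of Lemma~\ref{L-round}}
First check whether the edges of length zero contain a cycle, so that we may assume $g>0$. By Lemma~\ref{L-old}, one of $O(1)$ known values $\bar g$ satisfies $g\le\bar g\le2g$, and we try them all. Delete the edges longer than $\bar g$, and sample a forest from Lemma~\ref{L-ldd} with $\Delta=\bar g/8\le g/4$.

Let $C$ be a shortest cycle. In expectation, $O(\log n)$ of its edges join different trees. A non-forest edge with both endpoints in one tree closes a cycle with a tree path of length at most $g/2$. It therefore has length at least $g/2$, and $C$ has at most two such edges. So with probability at least $1/2$, $C$ has $O(\log n)$ non-forest edges.

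Let $\eta=\Theta(\eps\bar g/\log n)$, with a sufficiently small constant. Let $\tau(v)$ be the depth of $v$ in its tree, divided by $\eta$ and rounded down. Give a forest edge $(u,v)$ the new length $|\tau(u)-\tau(v)|$, and every other edge $e$ the new length $\lceil\ell(e)/\eta\rceil+2$. A forest path $Q$ consists of at most two vertical paths, so its new length differs from $\ell(Q)/\eta$ by at most $2$. A cycle $C'$ with $j$ non-forest edges has at most $j$ maximal forest paths. Its new length therefore lies between $\ell(C')/\eta$ and $\ell(C')/\eta+5j$. In particular, $C$ has new length at most $(1+\eps/c)g/\eta=O(\log n)$.

Contract the edges of new length zero, which form a forest. Every cycle of the resulting multigraph lifts to a cycle of $G$ with the same new length. Conversely, $C$ becomes a non-empty closed walk without repeated edges, which contains a cycle. Record the lift of the shortest loop, if there is one, and delete all loops. Run the assumed algorithm for each of the $O(\log n)$ possible values of the girth, stopping each run after time $T$, and lift the results. Repeat the whole experiment $O(\log n)$ times. Whp the shortest cycle found has length at most $(c+\eps)g$. \qed

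\subsection{Proof of Lemma~\ref{L-trees}}
This is a fixed-radius version of the cluster exploration of~\cite{TZ05,KRS23}. Let $A_0=V$ and $A_h=\emptyset$. For $0<i<h$, let $A_i$ contain each vertex of $A_{i-1}$ independently with probability $n^{-1/h}$. Compute $\delta(v,A_i)$ and a nearest vertex $p_i(v)\in A_i$ for all $v$ and $i$.

For each $i<h$ and $z\in A_i$, grow a tree $T_{i,z}$ from $z$. When a vertex $v$ joins the tree at depth $t$, scan the edges $e=(v,w)$, other than its parent edge, that satisfy
\begin{equation}\label{e-test}
t+\ell(e)\le\min\{\delta(w,A_{i+1})-1,\ (i+1)\varrho\}.
\end{equation}
If $w$ is new, add it as a child of $v$. Otherwise $e$ closes a cycle of length at most $2h\varrho\le\Lambda$, and we stop.

For each $i$, sort every adjacency list once by $\ell(e)$ minus the right side of~\eqref{e-test}. The edges to be scanned then form a prefix of the list, so a tree is built in time nearly linear in its size. A non-root vertex $w$ of $T_{i,z}$ satisfies $\delta(z,w)<\delta(w,A_{i+1})$. Whp each $w$ has $O(n^{1/h}\log n)$ such vertices $z\in A_i$. For $i<h-1$ this holds because one of that many nearest vertices of $A_i$ is sampled, and for $i=h-1$ it holds by the size of $A_{h-1}$. This bounds the total size.

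The \emph{level} of $u$ is the largest $i<h$ with $\delta(u,A_i)\le i\varrho$, and its home tree is $T_{i,p_i(u)}$. Consider a path of length at most $\varrho$ from $u$ to $v$, where the level $i$ of $u$ is at least the level of $v$. Let $Q$ be a shortest path from $p_i(u)$ to $u$, followed by this path. Then $\ell(Q)\le(i+1)\varrho<\delta(v,A_{i+1})$. By the triangle inequality, every prefix of $Q$ that ends at a vertex $w$ is shorter than $\delta(w,A_{i+1})$.

We show by induction that each prefix of $Q$ lies in the home tree of $u$, and that its last vertex has depth at most the length of the prefix. If the next edge is the parent edge of this vertex, the claim is clear. Otherwise the edge satisfies~\eqref{e-test}, because lengths are integers. It was therefore scanned and added to the tree. \qed

\subsection{Proof of Lemma~\ref{L-reg}}
Let $\sigma=2^{\sqrt{\log n}}$. We use a recursive procedure that keeps three upper bounds for each $i$: a bound $N_i$ on $|Z_i|$, a bound $D_i^+$ on the number of pieces of $Z_i$ starting at any one vertex, and a bound $D_i^-$ on the number ending at any one vertex. Initially all three equal $|Z_i|$. A call in which some set is empty returns at once. Any other call performs the following steps, where $\Gamma$ is fixed below.
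\begin{enumerate}
\item While some vertex lies on more than $\Gamma N_i/|S|$ pieces of some $Z_i$, add it to $S'$ and delete these pieces. Call the resulting system $\mathcal Z$.
\item Apply the following rule as long as possible. Let $v$ end a piece of $Z_{i-1}$ or start a piece of $Z_i$. If $v$ starts fewer than $D_i^+/\sigma$ pieces of $Z_i$, move them to a bin $(i,+)$ and delete the pieces of $Z_{i-1}$ that end at $v$. Symmetrically, if $v$ ends fewer than $D_{i-1}^-/\sigma$ pieces of $Z_{i-1}$, move them to a bin $(i-1,-)$ and delete the pieces of $Z_i$ that start at $v$.
\item For each bin $(i,\pm)$, recurse on $\mathcal Z$ with $Z_i$ replaced by the bin and $D_i^\pm$ divided by $\sigma$.
\item If the system left by step 2 has $|Z_i|<N_i/\sigma$ for some $i$, recurse on it with this $N_i$ divided by $\sigma$. Otherwise output it.
\end{enumerate}

Each vertex contributes to each bin at most once, so the bounds remain valid. Each recursive call divides one of the $3q$ bounds by $\sigma$, and a bound below $1$ forces an empty set. So the depth is $O(\sqrt{\log n})$. The number of calls is therefore at most some $\Gamma_0\lesssim1$ that does not depend on $\Gamma$. Set $\Gamma=q\sigma\Gamma_0$. A call adds at most $q|S|/\Gamma$ vertices to $S'$, so $|S'|\le|S|/\sigma$. Pieces have $O(\log n)$ edges, so each call takes nearly linear time.

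An output system satisfies (U1) and (U2) by step 2. By steps 1 and 4, each vertex lies on at most $\Gamma\sigma|Z_i|/|S|$ of the pieces of $Z_i$. This gives (U3), because $|L_0|\le|S|$.

Finally, consider a closed lap of the input to a call. If it loses a piece in step 1, it meets $S'$. If it loses a piece in step 2, consider the first time this happens. At that moment both of its pieces at $v$ are present, so one of them enters a bin, and the closed lap belongs to the corresponding recursive call. Otherwise it survives to step 4. By induction, it meets $S'$ or belongs to an output system. \qed

\end{document}
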